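# Counting Pollicott–Ruelle resonances without the contact hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a contact Anosov flow in dimension $n$, Datchev, Dyatlov and Zworski proved that a box of fixed size at frequency $E$ contains $O(E^{(n-1)/2})$ resonances. For general Anosov flows, Faure and Tsujii proved the bound $O(E^{(n-1)/(1+\beta_0)})$, where $\beta_0$ is the Hölder exponent of $E_u\oplus E_s$. We show that in dimension three this power loss never occurs. The count is $O(E)$ if the flow preserves no smooth volume, and $O(E\sqrt{\log E})$ otherwise. In every dimension we give an exponent in terms of entropy and Lyapunov exponents. It yields $O(E^{n-2+\varepsilon})$ for all Anosov flows.

## 1. Results

Let $M$ be a closed connected manifold of dimension $n=D+1$. Let $\varphi_t$ be a $C^\infty$ Anosov flow with generator $X$ and splitting $TM=\mathbb RX\oplus E_u\oplus E_s$. Let $\alpha$ be the invariant continuous one-form with $\alpha(X)=1$ and $\ker\alpha=E_u\oplus E_s$.

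For $V\in C^\infty(M;\mathbb C)$, the resonances are the poles of the meromorphic continuation of $(z-X-V)^{-1}:C^\infty\to\mathcal D'$ from $\operatorname{Re}z\gg1$. For $\beta>0$ put, with multiplicity,
$$N_\beta(E)=\#\{\text{resonances } z:\ \operatorname{Re}z>-\beta,\ |\operatorname{Im}z-E|\le1\}.$$
We let $E\to+\infty$. Complex conjugation handles negative $E$.

### Known results

- Faure and Sjöstrand [FS] proved the bound $o(E^{n-1})$ on average over windows of length $\sqrt E$.
- Datchev, Dyatlov and Zworski [DDZ] proved $N_\beta(E)=O(E^{(n-1)/2})$ for contact flows. This is sharp for geodesic flows of hyperbolic surfaces, and more generally under pinching [FT2].
- Faure and Tsujii [FT1] proved that if $\alpha$ is $\beta_0$-Hölder, with $0<\beta_0\le1$, then
$$N_\beta(E)=O\big(E^{(n-1)/(1+\beta_0)}\big).\tag{1.1}$$

To my knowledge (1.1) is the best previous bound for general Anosov flows. Its exponent can be arbitrarily close to $n-1$. The recent bounds of Jézéquel [Je] concern a different problem, counting in large discs for Gevrey flows.

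### New results

**Theorem 1.** *Let $n=3$. For all $V$ and $\beta$:*

*(a) if $\varphi_t$ preserves no smooth positive density, then $N_\beta(E)=O(E)$;*

*(b) otherwise, $N_\beta(E)=O(E\sqrt{\log E})$.*

For an ergodic invariant probability measure $\mu$, let $h_\mu$ be its entropy and $\chi_1(\mu),\dots,\chi_D(\mu)$ its nonzero Lyapunov exponents, with multiplicity. Define
$$\Theta=\inf_{\nu\in C(M),\ \nu>0}\ \sup_{\mu\text{ ergodic}}\left[\frac{h_\mu}{\mu(\nu)}+\sum_{l=1}^D\Big(1-\frac{|\chi_l(\mu)|}{\mu(\nu)}\Big)_+\right].\tag{1.2}$$

**Theorem 2.** *In every dimension, $N_\beta(E)=O(E^{\Theta+\varepsilon})$ for all $V$, $\beta$ and $\varepsilon>0$. Moreover,*
$$\Theta\le n-2,\qquad \Theta\le\frac{n-1}2+\frac12\inf_\nu\sup_\mu\sum_l\Big|1-\frac{|\chi_l(\mu)|}{\mu(\nu)}\Big|.\tag{1.3}$$

Theorem 1 follows from a counting criterion, Theorem 4.1, which also contains the theorem of [DDZ] and (1.1). Section 7 gives examples where Theorems 1 and 2 improve (1.1) by a power of $E$.

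The exponent $1$ is optimal in the class of all three-dimensional Anosov flows. No new lower bounds are claimed, and I do not know whether the logarithm in (b) is necessary.

### Methods and conventions

We work on cross-sections, as in [Ru, Je], and use the triangular decomposition of Baladi and Tsujii [BT]. Choosing cells according to the oscillation of $\alpha$ is an idea of [FT1]. Escape functions with a second large parameter are used in [SZ, DDZ]. The new ingredients are a cell size that varies with the point, an escape function built from dissipation, and a low-rank approximation of long iterates.

We use the following theorem ([DG, Theorem 4]; see also [GLP, DZ]). The function
$$d(z)=\exp\Big(-\sum_\gamma\frac{T_\gamma^\#}{T_\gamma}\,\frac{e^{-zT_\gamma+\int_\gamma V}}{|\det(I-P_\gamma)|}\Big),\qquad\operatorname{Re}z\gg1,$$
extends to an entire function whose zeros are the resonances, with multiplicity. Here $\gamma$ runs over closed orbits, with period $T_\gamma$, primitive period $T_\gamma^\#$ and linearized Poincaré map $P_\gamma$.

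We also use standard ergodic theory (see [FiH]): the variational principle for the pressure $P$, upper semicontinuity of entropy, and Ruelle's inequality. Applied in both time directions, the last bounds $h_\mu$ by both $\sum_{\chi_l>0}\chi_l$ and $\sum_{\chi_l<0}|\chi_l|$.

Fix an adapted Riemannian metric. Constants never depend on $E$. The notation $\asymp$ means comparability up to constants.

## 2. Transfer operators on a cross-section

Choose a finite union $\Sigma$ of open $D$-discs with disjoint closures transverse to $X$, and $\kappa\in C_c^\infty(\Sigma;[0,1])$, such that every open orbit segment of length $1$ meets $\{\kappa=1\}$ (see [Bo]). Successive crossings of $\Sigma$ are separated by a time at least $\tau_0>0$. Identify $\Sigma$ with an open subset of $\mathbb R^D$, and put $\Sigma_0=\operatorname{supp}\kappa$.

The set $\mathcal G=\{(x,t):x\in\Sigma,\ t>0,\ \varphi_tx\in\Sigma\}$ is a $D$-manifold. A *weight* is a function $g\in C_c^\infty(\mathcal G)$ supported where $x,\varphi_tx\in\Sigma_0$. Put
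$$\mathcal L_zu(x)=\sum_tg(x,t)e^{-zt}u(\varphi_tx),\qquad \operatorname{tr}^\flat\mathcal L_z=\sum_{\varphi_tx=x}\frac{g(x,t)e^{-zt}}{|\det(I-P_{x,t})|}.$$
Powers of $\mathcal L_z$ are operators of the same form. For $\operatorname{Re}z\gg1$ define
$$d_g(z)=\exp\Big(-\sum_{m\ge1}\frac1m\operatorname{tr}^\flat\mathcal L_z^m\Big).$$

**Lemma 2.1.** *There is a weight $g_1$, supported in $\tau_0\le t\le1$, with $d_{g_1}=d$.*

*Proof.* Take
$$g_1(x,t)=\kappa(x)\kappa(\varphi_tx)\,e^{\int_0^tV(\varphi_sx)ds}\prod_{0<s<t,\ \varphi_sx\in\Sigma}\big(1-\kappa(\varphi_sx)^2\big).$$
This is smooth by transversality and vanishes for $t>1$.

Consider the $l$-fold iterate of a primitive orbit of period $T$, with its crossings in $\mathbb R/lT\mathbb Z$. Give a set $S$ of crossings the mass $\prod_S\kappa^2\prod_{S^c}(1-\kappa^2)$. These masses sum to $1$, and the empty set has mass $0$.

Pairs $(S,p)$ with $|S|=m$ and $p\in S$ correspond $l$-to-one to the terms of $\operatorname{tr}^\flat\mathcal L_z^m$ from this orbit. Its total coefficient in $-\log d_{g_1}$ is therefore $1/l$, as in $d$. ∎

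### Cells

Let $\delta:M\to(0,\infty)$ be continuous and small. Call $x'$ a *$(K,t)$-neighbour* of $x$ if $|t|\le K$ and $\operatorname{dist}(x',\varphi_tx)<K\delta(x)$. Assume:

**(S1)** $\delta(x')\asymp\delta(x)$ for $(K,t)$-neighbours, with constants depending on $K$.

Choose a maximal family $x_v\in\Sigma_0$ with disjoint balls $B(x_v,\delta_v)$, where $\delta_v=\delta(x_v)$. By (S1), a fixed dilate of these balls covers $\Sigma_0$, and each fixed dilate has bounded overlap. So there are $\theta_v\in C_c^\infty(B(x_v,C\delta_v))$ with $\sum\theta_v^2=1$ on $\Sigma_0$ and $|\partial^\gamma\theta_v|\le C_\gamma\delta_v^{-|\gamma|}$.

Write $\mathbb R^D=\mathbb R^{D_u}\times\mathbb R^{D_s}$, where $D_u=\dim E_u$ and $D_s=\dim E_s$. Use the norm $|y|=\max(|y^u|,|y^s|)$. Let $B$ be its open unit ball and $Q$ its closed ball of radius $2$.

Let $A_v$ map the two factors isometrically onto $E_u(x_v)$ and $E_s(x_v)$, and then project to $T_{x_v}\Sigma$ along $X$. Put $\iota_v(y)=x_v+C_0\delta_vA_vy$, with $C_0$ so large that $\operatorname{supp}\theta_v\subset\iota_v(B)$. None of these choices depends on the weight.

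Given a weight $g$, an *edge* $e:v\to v'$ is a smooth function $\tau_e$ on $\iota_v(Q)$, with graph in $\mathcal G$, such that
$$b^0_e=\theta_v\cdot g(\cdot,\tau_e)\cdot\theta_{v'}\circ f_e,\qquad f_e(x)=\varphi_{\tau_e(x)}x,$$
is nonzero at some point $x_e$. Put $t_e=\tau_e(x_e)$ and $F_e=\iota_{v'}^{-1}f_e\iota_v$.

By (S1), the resulting graph has bounded degrees. The $F_e$ are embeddings, bounded in $C^\infty(Q)$, with Jacobians bounded below. By continuity of the splitting,
$$\|DF_e-\operatorname{diag}(U_e,S_e)\|+\|D^2F_e\|\to0\quad\text{uniformly as }\sup\delta\to0.\tag{2.1}$$
Here $U_e$ and $S_e$ are $\delta_v/\delta_{v'}$ times the matrices of $D\varphi_{t_e}|_{E_u(x_e)}$ and $D\varphi_{t_e}|_{E_s(x_e)}$ in suitable orthonormal bases.

Regard $B$ as a subset of $\mathbb T^D=(\mathbb R/2\pi\mathbb Z)^D$. On $\bigoplus_vL^2(\mathbb T^D)$ define
$$(\mathcal K_zu)_v=\sum_{e:v\to v'}b_{e,z}\cdot u_{v'}\circ F_e,\qquad b_{e,z}=\big(b_e^0\,e^{-z\tau_e+\phi_{v'}\circ f_e-\phi_v}\big)\circ\iota_v.\tag{2.2}$$
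The $\phi_v$ are arbitrary smooth functions. They cancel along periodic orbits, and $\sum\theta_v^2=1$. Hence the sums over fixed points satisfy $\operatorname{tr}^\flat\mathcal K_z^m=\operatorname{tr}^\flat\mathcal L_z^m$.

## 3. Reduction to finite matrices

For frequencies put $|\xi|=|\xi^u|+|\xi^s|$ and $q(\xi)=|\xi^u|-|\xi^s|$. Suppose $\|U_e^{-1}\|$ and $\|S_e\|$ are at most a constant less than $1$. For small $\delta$, (2.1) then gives $c_0>0$ with
$$q(DF_e^{\mathsf T}\eta)\ge q(\eta)+2c_0|\eta|.\tag{3.1}$$

Let $z_0=\sigma_0+iE$. Let $\Omega'\subset\Omega$ be the open discs about $z_0$ of radii $\sigma_0+\beta+1$ and $\sigma_0+\beta+2$. We always take $\sigma_0$ beyond the abscissae of convergence of $d$ and $d_g$, and so large that $\|\mathcal K_{z_0}\|\le1/8$. Then $\Omega'$ contains all resonances counted by $N_\beta(E)$, and $\operatorname{Re}z>-\beta-2$ on $\Omega$.

**Lemma 3.1.** *Assume (3.1), and assume $|\partial^\gamma b_{e,z}|\le C_\gamma\omega^{|\gamma|}$ for $z\in\Omega$, where $\omega\ge1$. There are constants $R_0,C_1$ with the following property. Let $R=R_0\omega^2$, and let $\Pi$ project each component onto the frequencies in*
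$$Z=\{\xi\in\mathbb Z^D:\ |q(\xi)|\le R,\ |\xi|\le C_1R\}.$$
*Then $d_g$ extends holomorphically to $\Omega$. It has the same zeros as $\det(I-J_z\Pi\mathcal K_z\Pi)$, where $J_z$ is a holomorphic family on the range of $\Pi$ with $\|J_z\|\le2$. For all $m$ and $N$,*
$$\|(J_z\Pi\mathcal K_z\Pi)^m-\Pi\mathcal K_z^m\Pi\|\le C_NC^mR^{-N}.\tag{3.2}$$
*The constants are independent of $\omega$ and of the number of cells, and $C$ is independent of $N$.*

*Proof.* Define the level of $\xi$ by $\ell(\xi)=0$ if $|q(\xi)|\le R$, and otherwise by
$$\ell(\xi)=\operatorname{sgn}q(\xi)\,\Big\lceil\frac{\log(|q(\xi)|/R)}{\log(1+c_0)}\Big\rceil.$$
Let $P_k$ project onto level $k$, and let $W$ be the Fourier multiplier $\Lambda^{-\ell(\xi)}$. Both $W$ and $W^{-1}$ preserve smooth functions. Write
$$W\mathcal KW^{-1}=\mathcal K^++\mathcal K^0+\mathcal K^-,\qquad \mathcal K^+=\sum_{j\ge1}\Lambda^{-j}\sum_kP_{k+j}\mathcal KP_k,\qquad\mathcal K^0=\Pi\mathcal K\Pi.$$
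Since $\|\mathcal K^+\|\le\|\mathcal K\|/(\Lambda-1)$, we can fix $\Lambda$ with $\|\mathcal K^+\|\le1/4$.

The entries of $\mathcal K^-$ have $\ell(\xi)\le\ell(\eta)$ and $(\xi,\eta)\notin Z^2$. An edge contributes
$$\Lambda^{\ell(\eta)-\ell(\xi)}(2\pi)^{-D}\int b_{e,z}(y)\,e^{i(\eta\cdot F_e(y)-\xi\cdot y)}dy.$$
For such a pair, $\varrho=|\xi|+|\eta|\ge R$. There are two cases.

- Both levels vanish and $|\eta|<2R/c_0$. For large $C_1$ we then have $|\xi|>C_1R\ge2|DF_e^{\mathsf T}\eta|$.
- Otherwise $q(\xi)\le q(\eta)+c_0|\eta|$, and (3.1) gives $|DF_e^{\mathsf T}\eta-\xi|\ge c_0|\eta|$.

In both cases $|DF_e^{\mathsf T}\eta-\xi|\ge c\varrho$. Integration by parts bounds the integral by $C_N(\omega/\varrho)^N\le C_N\varrho^{-N/2}$, and the prefactor is polynomially bounded in $\varrho$. Thus $\mathcal K^-$ is trace class. Since the degrees are bounded, $\|\mathcal K^-\|\le C_NR^{-N}$. Choose $R_0$ so that $\|\mathcal K^-\|\le1/4$.

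The diagonal entries of $(\mathcal K^+)^m$ vanish, and conjugation by $W$ preserves diagonal entries. All fixed points are nondegenerate, so Poisson summation gives
$$\operatorname{tr}^\flat\mathcal K^m=\operatorname{tr}\big[(\mathcal K^++\mathcal K^0+\mathcal K^-)^m-(\mathcal K^+)^m\big].$$
Near $z_0$ the three norms sum to less than $1$. Hence
$$\begin{aligned}d_g&=\det\big(I-(I-\mathcal K^+)^{-1}(\mathcal K^0+\mathcal K^-)\big)\\&=\det\big(I-(I-\mathcal K^+)^{-1}\mathcal K^-\big)\,\det\big(I-(I-\mathcal K^+-\mathcal K^-)^{-1}\mathcal K^0\big).\end{aligned}$$
Both factors are holomorphic on $\Omega$, and the first has no zeros. Take $J=\Pi(I-\mathcal K^+-\mathcal K^-)^{-1}\Pi$.

Since $\mathcal K^+$ strictly raises levels, $\Pi(I-\mathcal K^+)^{-1}\Pi=\Pi$ and $\Pi(\mathcal K^++\mathcal K^0)^m\Pi=(\mathcal K^0)^m$. So both terms in (3.2) equal $(\mathcal K^0)^m+O(C^m\|\mathcal K^-\|)$. ∎

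Apply the lemma with a small constant $\delta$, with $E=0$ and with $\beta$ arbitrary. It shows that every $d_g$ is entire.

Let $g_k$ be the weight of the $k$-th power of the operator with weight $g_1$. It is supported in $k\tau_0\le t\le k$, and $d_{g_k}=\prod_{\zeta^k=1}d_{\zeta g_1}$ is divisible by $d$. **It therefore suffices to count the zeros of $d_{g_{m_0}}$ for one large $m_0$.**

**Lemma 3.2.** *Let $\mathcal S_z,\mathcal R_z$ be holomorphic matrix families on $\Omega$. Suppose that $\|\mathcal S_z\|\le1/4$, $\operatorname{rank}\mathcal R_z\le r$, $\|\mathcal R_z\|\le H$ and $\|\mathcal S_{z_0}+\mathcal R_{z_0}\|\le1/4$. Then $\det(I-\mathcal S_z-\mathcal R_z)$ has at most $Cr\log(2+H)$ zeros in $\Omega'$.*

*Proof.* The function $\det(I-(I-\mathcal S_z)^{-1}\mathcal R_z)$ has the same zeros. Its modulus is at most $(1+2H)^r$ on $\Omega$ and at least $3^{-r}$ at $z_0$. Apply Jensen's formula. ∎

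## 4. A counting criterion with a variable scale

Embed $T^*M$ in a trivial bundle, so that $\alpha(x')-\alpha(x)$ makes sense. Let $\delta>0$ and $G$ be continuous real functions on $M$ that depend on $E$. For each $K$ and all large $E$, assume (S1) and the following.

**(S2)** For $t\ge0$,
$$\frac{\delta(x)}{\delta(\varphi_tx)}\,\|D\varphi_t|_{E_s(x)}\|+\frac{\delta(\varphi_tx)}{\delta(x)}\,\|(D\varphi_t|_{E_u(x)})^{-1}\|\le Ce^{-ct}.$$

**(S3)** $\delta(x)^2+\delta(x)|\alpha(x')-\alpha(x)|\le C_K/E$ for $(K,0)$-neighbours.

**(S4)** $|G(x')-G(x)|\le C_K$ for $(K,t)$-neighbours.

Let $\mathcal B_K$ be the open set of points $x$ that have, for some $t$, a $(K,t)$-neighbour $x'$ with $|G(x')-G(x)+t|>1/K$.

**Theorem 4.1.** *There is $K$ such that, for large $E$,*
$$N_\beta(E)\le C\int_{\mathcal B_K}\delta(x)^{-D}dx.$$
*In particular, (S1)–(S3) imply $N_\beta(E)\le C\int_M\delta^{-D}dx$.*

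The choice $G=0$, $\delta=E^{-1/(1+\beta_0)}$ recovers (1.1), and hence the theorem of [DDZ].

*Proof.* Take $g=g_{m_0}$. By (S1) and (S2), $\|U_e^{-1}\|+\|S_e\|\le Ce^{-ct_e}$ with $C$ independent of $m_0$. So we can fix $m_0$ for which (3.1) holds.

Let $a=\alpha|_\Sigma$. Invariance of $\alpha$ gives $f_e^*a=a+d\tau_e$. For a large constant $A$, choose in (2.2)
$$\phi_v(x)=iE\,a(x_v)\cdot(x-x_v)+AG(x_v).$$
The amplitude becomes $b^0_e\,e^{-(z-iE)\tau_e}e^{A(G(x_{v'})-G(x_v))}e^{iE\Psi_e}$, where $\Psi_e$ is real and
$$d\Psi_e(x)=Df_e(x)^{\mathsf T}\big(a(x_{v'})-a(f_ex)\big)-\big(a(x_v)-a(x)\big).$$
By (S3), $d\Psi_e=O(1/(E\delta_v))$. So the first derivatives of $E\Psi_e\circ\iota_v$ are bounded. Those of order $k\ge2$ are $O(E\delta_v^k)=O(1)$. With (S4), this shows that Lemma 3.1 applies with $\omega=1$.

The tubes $\{\varphi_sx':x'\in B(x_v,\delta_v),\ |s|<\tau_0/2\}$ are disjoint and have volume $\asymp\delta_v^D$. Call $v$ *bad* if its tube lies in $\mathcal B_K$. There are at most $C\int_{\mathcal B_K}\delta^{-D}$ bad cells.

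If $v$ is not bad, take $x=\varphi_sx'\notin\mathcal B_K$ in its tube. For large $K$, the point $x_v$ is a $(K,-s)$-neighbour of $x$. For each edge $e:v\to v'$, the point $x_{v'}$ is a $(K,\tau_e(x')-s)$-neighbour of $x$. Hence
$$G(x_{v'})-G(x_v)\le-\tau_0+2/K\le-\tau_0/2.$$

Write $\mathcal K=\mathcal K'+\mathcal K''$, where $\mathcal K''$ contains the edges leaving bad cells. On $\Omega$ we have $\|\mathcal K'\|\le Ce^{-A\tau_0/2}$, with $C$ independent of $A$ and $\sigma_0$. Fix $A$ so that this is at most $1/8$, then fix $\sigma_0$, and then $R$.

Now $\|J\Pi\mathcal K'\Pi\|\le1/4$. The matrix $J\Pi\mathcal K''\Pi$ has bounded norm, and its rank is at most $|Z|$ times the number of bad cells. Lemma 3.2 finishes the proof. ∎

## 5. Proof of Theorem 1

### 5.1. The form $\alpha$ in dimension three

The weak stable and unstable bundles are $C^{1+\gamma}$ for some $\gamma\in(0,1)$ [Ha, Corollary 1.8]. Choose nonvanishing $C^{1+\gamma}$ one-forms $\omega_u,\omega_s$, defined up to sign, with kernels $E_s\oplus\mathbb RX$ and $E_u\oplus\mathbb RX$. Then
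$$\varphi_t^*\omega_u=e^{u_t}\omega_u,\quad\varphi_t^*\omega_s=e^{-s_t}\omega_s,\qquad u_t=\int_0^t\lambda_u\circ\varphi_{t'}dt',\quad s_t=\int_0^t\lambda_s\circ\varphi_{t'}dt'.$$
For unit forms the rates $\lambda_u,\lambda_s$ are $C^{1+\gamma}$. Rescaling the forms replaces these rates by long time averages, so we may also assume they are positive. Put $j_t=u_t-s_t$. The Jacobian of $\varphi_t$ is $\asymp e^{j_t}$.

Take a smooth one-form $\vartheta$ with $\vartheta(X)=1$. Write its Lie derivative along $X$ as $k_u\omega_u+k_s\omega_s$. Evaluating on $X$, $E_u$ and $E_s$ shows that
$$\alpha=\vartheta+\Big(\int_0^\infty e^{-s_t}k_s\circ\varphi_t\,dt\Big)\omega_s-\Big(\int_{-\infty}^0e^{u_t}k_u\circ\varphi_t\,dt\Big)\omega_u.\tag{5.1}$$

For $x\in M$ and small $r>0$, define $t_-<0<t_+$ by $re^{u_{t_+}(x)}=re^{-s_{t_-}(x)}=1$. Put
$$b(t)=re^{u_t(x)}+re^{-s_t(x)}.$$
If $\operatorname{dist}(x,x')\le Kr$ and $t_-\le t\le t_+$, then
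$$\operatorname{dist}(\varphi_tx,\varphi_tx')+|u_t(x)-u_t(x')|+|s_t(x)-s_t(x')|\le C_Kb(t).\tag{5.2}$$

Indeed, for $t\ge0$ the length $l(t)$ of the image of the segment from $x$ to $x'$ satisfies $l(t)\le CKre^{u_t(x)}\exp(C\int_0^tl)$. This gives (5.2) as long as $Kre^{u_t(x)}$ is small. The time remaining until $t_+$ is $O_K(1)$. Negative times are symmetric.

### 5.2. The dissipative case

Assume that the flow preserves no smooth positive density.

**Lemma 5.1.** $\int_Me^{j_t/2}dx\le Ce^{-c|t|}$ *for some $c>0$.*

*Proof.* A change of variables reduces to $t>0$. A Bowen ball of length $t$ has volume $O(e^{-u_t})$ by the volume lemma [BR], and $j_t$ has bounded oscillation on it. So it suffices to show $P(-(\lambda_u+\lambda_s)/2)<0$.

Suppose not. Then an ergodic equilibrium state $\mu$ has $h_\mu\ge\mu(\lambda_u+\lambda_s)/2$. Ruelle's inequality forces $h_\mu=\mu(\lambda_u)=\mu(\lambda_s)$.

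A basic set on which $-\lambda_u$ has zero pressure is an attractor [BR]. The basic set carrying $\mu$ is therefore both an attractor and a repeller, so it equals $M$.

Now $-\lambda_u$ and $-\lambda_s$ have the same pressure and the same equilibrium state, so they are cohomologous [FiH]. The Jacobian along every closed orbit is then $1$. The smooth Livšic theorem [LMM] gives a smooth positive invariant density, a contradiction. ∎

Fix $\epsilon>0$ smaller than this $c$ and than $\frac12\min(\lambda_u,\lambda_s)$. Then
$$F(y)=\int_{\mathbb R}e^{\epsilon|t|+j_t(y)/2}dt\quad\text{belongs to }L^1(M).\tag{5.3}$$
For $\sigma\in\{0,\pm\epsilon\}$ put
$$w(x,r,t)=\min(1,re^{u_t(x)})\min(1,re^{-s_t(x)}),$$
$$\Phi_\sigma(x,r)=\int_{\mathbb R}e^{\sigma t}w\,dt,\qquad B_\sigma(x,r)=\int_{t_-}^{t_+}e^{\sigma t}w\,b(t)\,dt.$$

The function $\log w$ is uniformly Lipschitz in $t$. On $[t_-,t_+]$ we have $w=r^2e^{j_t}$. Outside this interval $e^{\sigma t}w$ decays exponentially. Since $b\asymp1$ near $t_\pm$, both tails of $\Phi_\sigma$ are $O(B_\sigma)$. Also $B_\sigma\le2\Phi_\sigma$.

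**Lemma 5.2.** *Let $|\tau|\le K$, $\operatorname{dist}(x',\varphi_\tau x)\le Kr$ and $K^{-1}\le r'/r\le K$. Put $\mathfrak c=(r'/r)^2e^{-j_\tau(x)}$. Then $\Phi_\sigma(x',r')\asymp\Phi_\sigma(x,r)$, and*
$$|e^{\sigma\tau}\Phi_\sigma(x',r')-\mathfrak c\,\Phi_\sigma(x,r)|\le C_KB_\sigma(x,r).$$

*Proof.* Let $t\in[t_-,t_+]$. Applying (5.2) to $x$ and $\varphi_{-\tau}x'$ gives $u_{t-\tau}(x')=u_t(x)-u_\tau(x)+O(b(t))$, and likewise for $s$. Hence
$$w(x',r',t-\tau)=\mathfrak c\,w(x,r,t)\,e^{O(b(t))}.$$
Indeed, when $b(t)$ is small neither minimum equals $1$. Otherwise the formula only asserts comparability.

The endpoints $t_\pm$ for $(x',r')$ are within $O_K(1)$ of those for $(x,r)$. So for both functions the contribution of $t\notin[t_-,t_+]$ is $O(B_\sigma(x,r))$. Multiply by $e^{\sigma t}$ and integrate. ∎

We have $cr^2\le\Phi_0(x,r)\le Cr$, and $\Phi_0(x,kr)\ge k\Phi_0(x,r)$ for $1\le k\le1/r$. We can therefore define continuous functions $\delta$ and $G$ by
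$$\Phi_0(x,\delta(x))=E^{-1},\qquad G(x)=\epsilon^{-1}\log\big(E\,\Phi_\epsilon(x,\delta(x))\big).$$
From now on $r=\delta(x)$.

**Conditions (S1), (S3), (S4).** Lemma 5.2 with $r'=r$, together with the growth of $\Phi_0$ in $r$, gives (S1). The same lemma with $r'=\delta(x')$ then gives (S4).

Split the integrals in (5.1) at $t_\pm$ and use (5.2). For $\operatorname{dist}(x,x')\le Kr$ this gives
$$r|\alpha(x')-\alpha(x)|\le C_K\Big(r^2+r^2\!\int_{t_-}^{t_+}e^{j_t}dt+re^{-s_{t_+}}+re^{u_{t_-}}\Big)\le C_K\Phi_0(x,r).$$
This proves (S3).

**Condition (S2).** Fix $y$. With $x=\varphi_{-t}y$, put
$$p(t)=\delta(x)e^{u_t(x)},\qquad p_*(t)=\delta(x)e^{-s_t(x)}.$$
The equation defining $\delta(x)$ reads $\Psi(p(t),p_*(t))=E^{-1}$, where
$$\Psi(p,p_*)=\int_{\mathbb R}\min(1,pe^{u_{t'}(y)})\min(1,p_*e^{-s_{t'}(y)})\,dt'.$$
The function $\Psi$ is $C^1$. At $(p(t),p_*(t))$,
$$p\,\partial_p\Psi=\int_{-\infty}^{t_+}w(x,r,t')dt',\qquad p_*\partial_{p_*}\Psi=\int_{t_-}^\infty w(x,r,t')dt'.$$
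By the tail bound, both are $\asymp E^{-1}$. Also $\frac d{dt}\log(p/p_*)=(\lambda_u+\lambda_s)(x)\ge c$. Implicit differentiation gives
$$\frac d{dt}\log p\ge c,\qquad\frac d{dt}\log p_*\le-c.\tag{5.4}$$
Since $p(0)=p_*(0)=\delta(y)$, this proves (S2).

**The size of $\mathcal B_K$.** Let $x'$ be a $(K,\tau)$-neighbour of $x$, and take $r'=\delta(x')$. Lemma 5.2 with $\sigma=0$ gives $\mathfrak c=1+O(B_0/\Phi_0)$. With $\sigma=\epsilon$ it then gives
$$|G(x')-G(x)+\tau|\le C_K\big(B_0/\Phi_0+B_\epsilon/\Phi_\epsilon\big).$$
By Theorem 4.1 and Chebyshev's inequality, it remains to prove
$$\int_M\delta^{-2}\,\frac{B_\sigma}{\Phi_\sigma}\,dx\le CE\qquad(\sigma=0,\epsilon).\tag{5.5}$$

By Cauchy–Schwarz, $\Phi_\sigma^{-1}\le E^2\Phi_{-\sigma}$. Also $\sup_t w\le C\Phi_0=C/E$. So for $t,t'\in[t_-,t_+]$,
$$E\,w(x,r,t')\le C\Big(\frac{w(x,r,t')}{w(x,r,t)}\Big)^{1/2}=Ce^{j_{t'-t}(\varphi_tx)/2}.$$
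Using the tail bound for $\Phi_{-\sigma}$, we obtain $e^{\sigma t}/\Phi_\sigma\le CE\,F(\varphi_tx)$. The left side of (5.5) is therefore at most
$$CE\int_M\int_{t_-}^{t_+}e^{j_t(x)}b(t)F(\varphi_tx)\,dt\,dx\le CE\int_MF(y)\int_{\{p(t)\le1,\ p_*(t)\le1\}}\big(p(t)+p_*(t)\big)\,dt\,dy,$$
where we substituted $y=\varphi_tx$. The inner integral is bounded by (5.4), and $F\in L^1$ by (5.3). This proves (5.5) and Theorem 1(a). ∎

### 5.3. The volume-preserving case

Now $j_t$ is bounded. The form $\alpha$ is then Zygmund: on every ball of radius $r$ it is within $O(r)$ of an affine function. This is due to Foulon and Hasselblatt [FoH]. We include a short derivation.

For $t\ge0$, the variational equation gives $\|D^2\varphi_t\|\le Ce^{2u_t}$. Let $0\le t\le t_+$. By (5.2), the gradient of $e^{-s_t}k_s\circ\varphi_t$ oscillates on $B(x,r)$ by at most $Ce^{j_t}(re^{u_t})^\gamma$. The integral of this over $[0,t_+]$ is bounded. The part $t>t_+$ of the first integral in (5.1) is $O(e^{-s_{t_+}})=O(r)$. So that integral is Zygmund. The second is symmetric, and multiplication by a Lipschitz function preserves the property.

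Put
$$H(x,r)=1+r^{-1}\sup_{\operatorname{dist}(x,x')\le r}|\alpha(x')-\alpha(x)|.$$
Using a partition of unity, represent $\alpha$ by finitely many compactly supported Zygmund functions $a$ on $\mathbb R^3$. Their even mollifications $a_r$ satisfy
$$|a-a_r|\le Cr,\qquad|\nabla^2a_r|\le C/r,\qquad|\nabla a_r-\nabla a_{r'}|\le C\quad(r\le r'\le2r).$$
Hence $H(x,r)\asymp1+\sum_a|\nabla a_r(x)|$. For small $r,r'$ it follows that
$$H(x',r')\le CH(x,r)+C\log\frac{r+r'+\operatorname{dist}(x,x')}{\min(r,r')}.\tag{5.6}$$

The second differences of $a$ at scale $r$ are $O(r)$ in $L^2$. By Plancherel, $\int_{|\xi|\asymp2^k}|\xi|^2|\hat a|^2d\xi\le C$ for every $k$. Summing over scales gives
$$\int_MH(x,r)^2dx\le C\log(1/r).\tag{5.7}$$

Let $\lambda$ be the minimum of $\lambda_u$ and $\lambda_s$ over $M$, and set
$$\widetilde H(x)=\int_{\mathbb R}e^{-\lambda|t|}H(\varphi_tx,E^{-1/2})\,dt,\qquad\delta=(E\widetilde H)^{-1/2}\le CE^{-1/2}.$$
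Then $|\log\delta(\varphi_tx)-\log\delta(x)|\le\lambda|t|/2$, which gives (S2).

If $\operatorname{dist}(x,x')\le KE^{-1/2}$, then (5.6) gives
$$H(\varphi_tx',E^{-1/2})\le CH(\varphi_tx,E^{-1/2})+C_K(1+|t|).$$
Thus $\widetilde H(x')\asymp\widetilde H(x)$, and (S1) follows.

Invariance of $\alpha$ and (5.6) give $H(\varphi_tx,r)\asymp H(x,r)$ for $|t|\le1$. So $H(x,E^{-1/2})\le C\widetilde H(x)$. By (5.6) again,
$$H(x,K\delta(x))\le C_K\big(\widetilde H(x)+\log(2+\widetilde H(x))\big)\le C_K\widetilde H(x),$$
which is (S3).

Theorem 4.1, invariance of the volume and (5.7) now give
$$N_\beta(E)\le CE\int_M\widetilde H\,dx\le CE\sqrt{\log E}.$$
This proves Theorem 1(b). ∎

## 6. Proof of Theorem 2

Fix $\nu$, and fix $\Theta'$ larger than the supremum in (1.2) for this $\nu$. We use the weight $g_{m_0}$, a constant $\delta$, and $\phi_v=0$. We choose $m_0$ large and then $\delta$ small, both independent of $E$. The aim is to approximate $\Pi\mathcal K_z^{2m}\Pi$, with $m\asymp\log E$, by a matrix of rank about $E^{\Theta'}$.

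### 6.1. A sum over paths

Let $\nu_t=\int_0^t\nu\circ\varphi_s\,ds$. Let $\mathfrak s_1,\dots,\mathfrak s_D$ be the singular values of $(D\varphi_t|_{E_u(x)})^{-1}$ and of $D\varphi_t|_{E_s(x)}$. Put
$$\psi_t(x)=\sum_l\big(\nu_t(x)+\log\mathfrak s_l\big)_+,\qquad\nu_e=\nu_{t_e}(x_e),\qquad\psi_e=\psi_{t_e}(x_e).$$

**Lemma 6.1.** *Given $C_*\geq 1$, if $m_0$ is large and $\delta$ is small, then*
$$\sum_{\text{finite paths }w}\ \prod_{e\in w}C_*e^{\psi_e-\Theta'\nu_e}<\infty.$$

*Proof.* The family $\psi_t$ is subadditive, being a sum of logarithms of norms on exterior algebras. For ergodic $\mu$, Oseledets' theorem gives $\mu(\psi_t)/t\to\sum_l(\mu(\nu)-|\chi_l(\mu)|)_+$.

The upper semicontinuous functions
$$\mu\mapsto h_\mu+2^{-k}\mu(\psi_{2^k})-\Theta'\mu(\nu)$$
therefore decrease to a limit that is negative on ergodic measures. By ergodic decomposition it is negative on all invariant measures. By compactness, one of these functions has negative maximum.

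So for some $t_1$ the function $\phi=\psi_{t_1}/t_1-\Theta'\nu$ has pressure $-4\eta<0$. Subadditivity gives $\psi_t-\Theta'\nu_t\le\int_0^t\phi\circ\varphi_s\,ds+C$.

A path $w$ of length $l$ is followed by an orbit segment through the sets $\iota_v(Q)$; see §6.2. Let $x_w$ be its starting point and $T_w\ge lm_0\tau_0/2$ its duration. For small $\delta$, the term of $w$ is at most
$$C_2^l\exp\int_0^{T_w}\phi(\varphi_sx_w)\,ds,$$
with $C_2$ independent of $m_0$.

For an integer $T$, take a maximal $(T,\delta)$-separated set $Y_T$. Assign each $w$ with $\lceil T_w\rceil=T$ to a point $x\in Y_T$ whose Bowen ball contains $x_w$.

A path is determined by its vertices and its crossing times rounded to precision $\tau_0/4$. There are at most $(Cm_0)^l$ sequences of rounded times. Given $x$ and a rounded time, transversality leaves boundedly many choices of vertex. So at most $(C_3m_0)^l$ paths of length $l$ are assigned to $x$, with $C_3$ independent of $m_0$.

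We have $\sum_{x\in Y_T}\exp\int_0^T\phi(\varphi_sx)ds\le Ce^{-3\eta T}$. For small $\delta$, the function $\phi$ varies by at most $\eta$ over distance $\delta$. The whole sum is thus at most
$$C\sum_T\ \sum_{l\le2T/(m_0\tau_0)}(C_2C_3m_0)^l\,e^{-2\eta T},$$
which is finite for large $m_0$. ∎

### 6.2. Pasts and futures

Take $m_0$ so large that $\|U_e^{-1}\|,\|S_e\|\le1/10$. Let $\epsilon_1>0$ be small, depending on $m_0$.

By (2.1), for small $\delta$ we can solve the unstable component of $y'=F_e(y)$ for $y^u$ by contraction. For $y,y'\in Q$ the equation becomes
$$(y^u,y'^s)=\Gamma_e(y'^u,y^s),\qquad\|D\Gamma_e-\operatorname{diag}(U_e^{-1},S_e)\|+\|D^2\Gamma_e\|\le\epsilon_1.\tag{6.1}$$
These are the coordinates used in [Ru]. The map $\Gamma_e$ is a $\frac14$-contraction that sends some point of $B$ into $B$. So it maps $Q$ into the ball of radius $7/4$.

A *past* $\mathbf p$ consists of a path $(e_{-m},\dots,e_{-1})$ and a point $p\in\mathbb R^{D_s}$ with $|p|\le1$. A *future* $\mathbf f$ consists of a path $(e_0,\dots,e_{m-1})$ and a point $p'\in\mathbb R^{D_u}$ with $|p'|\le1$. They are *compatible* if the paths concatenate.

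For a compatible pair, the contraction principle in the supremum norm gives a unique sequence $y_k=y_k(\mathbf p,\mathbf f)\in Q$ with
$$y_{k+1}=F_{e_k}(y_k),\qquad y^s_{-m}=p,\qquad y_m^u=p'.$$
Let $T(\mathbf p,\mathbf f)=\sum_k\tau_{e_k}(y_k)$ be its duration. Here and below we read $\tau_e$ in the chart $\iota_v$.

Let $\Delta_k$ be the difference of two such sequences with the same past. As long as their edges agree, induction from $\Delta^s_{-m}=0$ using (6.1) gives
$$|\Delta_k^s|\le2\epsilon_1|\Delta_k^u|,\qquad|\Delta_k|\le\tfrac14|\Delta_{k+1}|.\tag{6.2}$$
For sequences with the same future, exchange $u$ and $s$ and reverse time.

A *rectangle* is a measurable product set $\mathcal P\times\mathcal F$ of compatible pairs. On a rectangle write
$$\Box T=T(\mathbf p,\mathbf f)-T(\mathbf p',\mathbf f)-T(\mathbf p,\mathbf f')+T(\mathbf p',\mathbf f'),$$
and similarly for other functions.

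**Lemma 6.2.** *Let $L\ge1$ and $m\ge CL$. The compatible pairs can be partitioned into $O(Le^{\Theta'L})$ rectangles. On each of them, $y_0$ varies by $O(e^{-L/2})$ and $\Box T=O(Le^{-L})$.*

*Proof.* Let $k_+>0$ be minimal with $\sum_{0\le k<k_+}\nu_{e_k}\ge L/2$. Let $k_-<0$ be maximal with $\sum_{k_-\le k<0}\nu_{e_k}\ge L/2$. First partition the pairs according to $k_\pm$ and the path $w=(e_{k_-},\dots,e_{k_+-1})$. The parts are rectangles. Fix one, and for $k_-\le k\le k_+$ put
$$r_k=4\exp\Big(-\sum_{k\le l<k_+}\nu_{e_l}\Big),\qquad r_k'=4\exp\Big(-\sum_{k_-\le l<k}\nu_{e_l}\Big).$$
Thus $r_kr_k'=4r_{k_-}=4r'_{k_+}$.

On a subrectangle, let $\mathsf u_k$ (for $k\le k_+$) be the supremum of the change in $y_k$ when only the future changes. Let $\mathsf s_k$ (for $k\ge k_-$) be the same when only the past changes. Say the subrectangle has *type $(i,j)$* if
$$\mathsf u_k\le r_k\quad(i\le k\le k_+),\qquad\mathsf s_k\le r_k'\quad(k_-\le k\le j).$$
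Initially the type is $(k_+,k_-)$. We subdivide until it is $(k_-,k_+)$.

*Second differences.* For type $(i,j)$ put $\rho=\max(r_i,r_j')$. By (6.2), $\mathsf u_k\le\max(r_k,\rho)$ and $\mathsf s_k\le\max(r_k',\rho)$ for $k_-\le k\le k_+$. Hence
$$\mathsf u_k\mathsf s_k\le4\rho,\qquad\mathsf u_{k+1}\mathsf s_k\le C\rho,\qquad\mathsf u_{k_-},\ \mathsf s_{k_+}\le\rho,$$
where $C$ depends on $m_0$ but not on $\epsilon_1$.

Let $Y$ be the supremum of $|\Box y_k|$ over the subrectangle and over $k_-\le k\le k_+$. Bilinear interpolation between the four arguments of $\Gamma_{e_k}$ gives
$$|\Box(y_k^u,y_{k+1}^s)|\le\tfrac14Y+\epsilon_1\mathsf u_{k+1}\mathsf s_k\qquad(k_-\le k<k_+).$$
The two remaining components, $\Box y^u_{k_+}$ and $\Box y^s_{k_-}$, are at most $4\epsilon_1\rho$ by (6.2). Therefore
$$Y\le C\epsilon_1\rho.\tag{6.3}$$
Choose $\epsilon_1$ so that $(C+1)\epsilon_1\le\frac12e^{-m_0\max\nu}$.

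*Subdivision.* Suppose the type is not final and $r_i\ge r_j'$. Then $i>k_-$. Put $e=e_{i-1}$, so that $r_{i-1}=e^{-\nu_e}\rho$, and fix one past $\mathbf p_*$ in the subrectangle.

By (6.1) and (6.2), the points $y^u_{i-1}(\mathbf p_*,\mathbf f)$ lie within $\epsilon_1\rho$ of a translate of $U_e^{-1}(\{|y^u|\le\rho\})$. They are therefore covered by at most
$$C_D\prod_l\max\big(1,e^{\nu_e}\mathfrak s_l(U_e^{-1})\big)$$
disjoint grid cubes of diameter $r_{i-1}/2$, where $C_D$ depends only on $D$.

Partition the futures according to these cubes. On each piece, (6.2) and (6.3) give $\mathsf u_{i-1}\le r_{i-1}/2+Y\le r_{i-1}$. So the new type is $(i-1,j)$. If $r_j'>r_i$, partition the pasts in the same way using $S_{e_j}$, to reach type $(i,j+1)$.

*Counting.* Each edge of $w$ is used once in each direction. This gives at most $\prod_{e\in w}C_D^2e^{\psi_e}$ final pieces. We have $\sum_{e\in w}\nu_e\le L+C$, and there are $O(L)$ positions for the origin in $w$. Lemma 6.1 with $C_*=C_D^2$ bounds the total by $O(Le^{\Theta'L})$.

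*Final pieces.* Here $\rho\le4e^{-L}$ and $\mathsf u_0,\mathsf s_0\le4e^{-L/2}$. Each of the $O(L)$ indices $k_-\le k<k_+$ contributes $O(Y+\mathsf u_k\mathsf s_k)=O(\rho)$ to $\Box T$. An index $k\ge k_+$ contributes $O(\mathsf s_k)$, and an index $k<k_-$ contributes $O(\mathsf u_k)$. By (6.2) these last contributions sum to $O(\rho)$. ∎

### 6.3. Low-rank approximation

Lemma 3.1 applies with $\omega=E$ and $R=R_0E^2$. Fix $0<\varepsilon<1/2$ and put $L=(1+2\varepsilon)\log E$. Choose $m\asymp\log E$ so large that Lemma 6.2 applies and $2^m\ge C_1R$.

**The kernel.** Write $y_0=(x,y)$. A past and $x$ determine $y_{-m},\dots,y_0$. In particular they determine $y=\gamma_{\mathbf p}(x)$, $y^u_{-m}=\pi_{\mathbf p}(x)$ and the duration $T_{\mathbf p}(x)$ of that half of the orbit. Similarly, a future and $y$ determine $x=\gamma_{\mathbf f}(y)$ and $T_{\mathbf f}(y)$.

Differentiating the contraction equations shows that each $y_k$ is bounded in every $C^N$, uniformly in $m$, as a function of the boundary data. By the argument for (6.2), $\|D\gamma_{\mathbf p}\|\le2\epsilon_1$ and $\|D\pi_{\mathbf p}\|\le4^{-m}$. Interpolation gives $\|D\pi_{\mathbf p}\|_{C^N}\le C_N2^{-m}$. The same bounds hold for futures.

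In the integral for a matrix entry of $\mathcal K_z^{2m}$, change variables from $y_{-m}$ to $(p,p')$. The Jacobian is
$$|\det D\pi_{\mathbf p}|\;\det(I-D\gamma_{\mathbf f}D\gamma_{\mathbf p})^{-1}\,|\det\partial_{p'}\gamma_{\mathbf f}|.$$
The entry with row $(v,\xi)$ and column $(v',\eta)$ is therefore
$$\iint a_{\mathbf p}(x)\,a_{\mathbf f}(y)\,\frac{e^{-iET(\mathbf p,\mathbf f)}}{\det(I-D\gamma_{\mathbf f}(y)D\gamma_{\mathbf p}(x))}\,d\mathbf p\,d\mathbf f.\tag{6.4}$$
The integral is over compatible pairs and includes the sum over paths. With $\tilde b_e=b_{e,z}e^{iE\tau_e}$, the amplitudes are
$$a_{\mathbf p}=(2\pi)^{-D}e^{-i\xi\cdot y_{-m}}|\det D\pi_{\mathbf p}|\prod_{k<0}\tilde b_{e_k}(y_k),\qquad a_{\mathbf f}=e^{i\eta\cdot y_m}|\det\partial_{p'}\gamma_{\mathbf f}|\prod_{k\ge0}\tilde b_{e_k}(y_k).$$
We set $a_{\mathbf p}=0$ unless $\mathbf p$ starts at $v$, and $a_{\mathbf f}=0$ unless $\mathbf f$ ends at $v'$.

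The determinants do not vanish, so these amplitudes are smooth. For $\xi,\eta\in Z$ their $C^N$ norms are at most $C_NE^C$, with $C$ independent of $N$. They are holomorphic in $z$. The total measure in (6.4) and the rank of $\Pi$ are both $O(E^C)$.

**Separation of variables.** In each rectangle of Lemma 6.2, fix a value $(x_*,y_*)$ of $y_0$. Subdivide so that $D\gamma_{\mathbf p}(x_*)$ and $D\gamma_{\mathbf f}(y_*)$ vary by at most $E^{-\varepsilon}$. This multiplies the number of rectangles by $O(E^{2D_uD_s\varepsilon})$. On each new rectangle,
$$(x,y)=(x_*,y_*)+O(E^{-\varepsilon}),\qquad E\,\Box T=O(E^{-\varepsilon}).$$

Call a function on such a rectangle *separable* if it is polynomially bounded in $E$ and has the following property. For each $N$, it is within $C_NE^{-N}$ of a sum of at most $C_N$ products of a bounded measurable function of $\mathbf p$ and one of $\mathbf f$. The constants must be uniform over the rectangles.

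Sums and products of separable functions are separable. Taylor's formula gives a composition rule. Suppose $k$ is separable and within $O(E^{-\varepsilon})$ of a constant. Suppose the function $\chi$ depends only on $\mathbf p$, or only on $\mathbf f$, and that $\|\chi\|_{C^N}\le C_NE^C$ near that constant, with $C$ independent of $N$. Then $\chi(k)$ is separable.

Fix a pair $(\mathbf p_*,\mathbf f_*)$ in the rectangle, and let $A=I-D\gamma_{\mathbf f_*}(y_*)D\gamma_{\mathbf p_*}(x_*)$. The map
$$x'\mapsto x'+A^{-1}\big(\gamma_{\mathbf f}(\gamma_{\mathbf p}(x'))-x'\big)$$
fixes $x$. Its derivative is $O(E^{-\varepsilon})$ within distance $O(E^{-\varepsilon})$ of $x_*$. Its $N$-th iterate at $x_*$ is separable by the composition rule, and is within $C_NE^{-N\varepsilon}$ of $x$.

Thus $x$ is separable. So are $y$, the reciprocal determinant in (6.4), and $T=T_{\mathbf p}(x)+T_{\mathbf f}(y)$. Finally,
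$$e^{-iET(\mathbf p,\mathbf f)}=e^{-iE\Box T}\,e^{-iET(\mathbf p,\mathbf f_*)}\,e^{-iET(\mathbf p_*,\mathbf f)}\,e^{iET(\mathbf p_*,\mathbf f_*)}$$
is separable, because $E\,\Box T$ is separable and $O(E^{-\varepsilon})$.

Expand $a_{\mathbf p}$ at $x_*$ and $a_{\mathbf f}$ at $y_*$. Up to $O(E^{-N})$, the integrand in (6.4) becomes a sum of $C_N$ products of a function of $(\mathbf p,v,\xi,z)$ and a function of $(\mathbf f,v',\eta,z)$. These functions are holomorphic in $z$. Each product integrates over the rectangle to a matrix of rank at most one.

**Conclusion.** Sum over the rectangles, take $N$ large and use (3.2). For large $E$ we get a holomorphic decomposition $(J_z\Pi\mathcal K_z\Pi)^{2m}=\mathcal S_z+\mathcal R_z$ with
$$\|\mathcal S_z\|\le\tfrac14,\qquad\|\mathcal R_z\|\le E^C,\qquad\operatorname{rank}\mathcal R_z\le CE^{(1+2\varepsilon)\Theta'+2D_uD_s\varepsilon}\log E.$$
The function $\det(I-J_z\Pi\mathcal K_z\Pi)$ divides $\det(I-\mathcal S_z-\mathcal R_z)$. Lemma 3.2 therefore bounds $N_\beta(E)$ by $C\log E$ times this rank bound. Since $\Theta'$ can be taken arbitrarily close to $\Theta$, and $\varepsilon$ is arbitrary, the first assertion of Theorem 2 follows.

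### 6.4. Proof of (1.3)

Take $\nu=\log|\det D\varphi_1|_{E_u}|$, so that $\mu(\nu)=\sum_{\chi_l>0}\chi_l$. The bracket in (1.2) then equals
$$D-1+\frac1{\mu(\nu)}\Big(h_\mu-\sum_{\chi_l<0}\min(\mu(\nu),|\chi_l|)\Big).$$
The last sum is at least $\min(\mu(\nu),\sum_{\chi_l<0}|\chi_l|)$, which is at least $h_\mu$ by Ruelle's inequality. Hence $\Theta\le D-1=n-2$.

For the second bound, use $h_\mu\le\frac12\sum_l|\chi_l|$ and the identity $\frac x2+(1-x)_+=\frac12+\frac12|1-x|$. ∎

## 7. Comparison with the Hölder bound

For the suspension of a diffeomorphism $f$ with roof $\tau$, the restriction $a$ of $\alpha$ to the base satisfies $f^*a=a+d\tau$. So for a stable vector $e$,
$$a(e)=-\sum_{j\ge0}d\tau(Df^je).\tag{7.1}$$

**Dimension three.** Take an Anosov diffeomorphism of $\mathbb T^2$ that equals $(x,y)\mapsto(\mu_ux,\mu_sy)$ near a fixed point. By weakening the contraction of a linear automorphism near that point, we can make $\mu_s<1$ arbitrarily close to $1$ with $\mu_u$ fixed.

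Take a roof that is constant near the fixed point. The function $A(x)=a_{(x,0)}(\partial_y)$ then satisfies $A(x)=\mu_sA(\mu_ux)$ for small $x$. By (7.1), a change of the roof away from the fixed point makes $A$ nonzero at some small $x$.

It follows that $\beta_0\le|\log\mu_s|/\log\mu_u$. For these flows the exponent in (1.1) is arbitrarily close to $2$, whereas Theorem 1 gives $O(E)$.

**Dimension five.** Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalue $\lambda>1$, and let $k\ge2$. Suspend $A\times A^k$ on $\mathbb R^4/\mathbb Z^4$ with roof $2+\cos2\pi(x_1+x_3)$.

Let $e$ be the stable eigenvector of the first factor. Then (7.1) has Fourier coefficients of size $\asymp\lambda^{-j}$ at frequencies of size $\asymp\lambda^{kj}$. So $\beta_0\le1/k$, and the exponent in (1.1) is at least $4k/(k+1)$.

Choose $\nu$ with integral $k\log\lambda$ between consecutive returns to the base. Then (1.3) gives
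$$\Theta\le3-\frac1k<\frac{4k}{k+1}.$$
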